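\documentclass[12pt]{amsart}
\usepackage{geometry}
\usepackage{amsmath,amssymb,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\bE}{\mathbb{E}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\de}{\delta}
\newcommand{\si}{\sigma}
\newcommand{\ep}{\varepsilon}
\newcommand{\Mod}{\operatorname{Mod}}
\newcommand{\Adm}{\operatorname{Adm}}
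\newcommand{\Dom}{\operatorname{Dom}}
\newcommand{\BL}{\operatorname{BL}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\tr}{\operatorname{tr}}

\title[Effective resistance and random trees]{Effective resistance embeds into random trees with constant distortion}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the effective resistance metric of every weighted graph is, up to a universal constant, an average of tree metrics that dominate it. For general metrics on $n$ points the optimal loss in such an approximation is of order $\log n$. Consequently, optimal transport with resistance as the cost embeds into $\ell_1$ with universally bounded distortion. The proof combines an estimate for harmonic measure that is summable over scales with a general procedure for straightening trees.

We also consider the $p$-modulus metrics $\de_p$, which include effective resistance at $p=2$. For every $1<p<\infty$ we construct padded random partitions whose quality depends only on $p$. It follows that the modulus metric $\Mod_p^{-1/p}$ embeds into random ultrametrics, and into $\ell_1$, with distortion independent of the graph.
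\end{abstract}

\maketitle

\section{Introduction}

The $p$-modulus of the family of paths joining two vertices measures how well these vertices are connected. Albin, Clemens, Fernando and Poggi-Corradini \cite{ACFP} used blocking duality to show that $\de_p=\Mod_p^{-1/(p-1)}$ is a metric; see also Herbster \cite{Herbster}. What kind of metric is it? Kalman and Krauthgamer \cite{KK} raise this as a question about embeddings. The two ends of the family are understood. At $p=1$ the reciprocal of modulus is the mincut ultrametric, which is described by a single tree. At $p=\infty$ one finds shortest-path metrics, which can be as complicated as any metric. In between lies effective resistance, $R=\de_2$.

A standard way to compare a metric $d$ with trees is to look for a random tree $T$ such that $d\le d_T$ always and $\bE d_T\le Cd$, see \cite{AKPW,Bartal}. Problems whose cost is a nonnegative combination of distances can then be moved to a tree, at the price of the \emph{distortion} $C$. The following is known.
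\begin{itemize}
\item[-] {\it General metrics.} On $n$ points one can take $C=O(\log n)$ \cite{FRT}. This is optimal even for planar grids \cite{AKPW} and for series-parallel graphs \cite{GNRS}.
\item[-] {\it Special families.} Bounded distortion is possible for outerplanar graphs \cite{GNRS}, graphs of bounded pathwidth \cite{LS}, and a face of a planar graph (see \cite{Filtser}). It is also possible for each hyperbolic group, and for snowflakes of compact spaces of finite Nagata dimension \cite{Gartland}; see also \cite{AM}.
\item[-] {\it Effective resistance.} Every graph can be cut into pieces of small resistance diameter by removing a small fraction of the total conductance, with no logarithmic loss \cite{AALO,PSZZ}. These results control an average over the edges. For embedding $R$ into random trees we know of no earlier bound better than $O(\log n)$.
\end{itemize}

Our main result, Theorem~\ref{thm:main}, removes the logarithm. \emph{There is a universal constant $C$ such that every finite connected weighted graph admits a random tree $T$ on the same vertices with}
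\[
R(x,y)\le d_T(x,y)\qquad\text{and}\qquad \bE\, d_T(x,y)\le C\,R(x,y)\qquad\text{for all }x,y.
\]
Nothing is assumed about the size, degrees, weights or topology of the graph. Since commute time is a multiple of resistance, the same holds for the commute time metric of every finite irreducible reversible Markov chain.

Section~\ref{sec:prelim} collects the facts we need about modulus and potentials. The rest of the paper is arranged as follows.
\begin{itemize}
\item In Section~\ref{sec:partitions} we construct padded random partitions for every $\de_p$ (Theorem~\ref{thm:padded}). They give bounded distortion for $\de_p^\alpha$ whenever $\alpha<1$ (Theorem~\ref{thm:snowflake}), and this covers the metrics studied in \cite{AFP,KK}. At $\alpha=1$, partitions alone lose a constant at every scale, hence a logarithm in total.
\item In Section~\ref{sec:straight} we show, for an arbitrary metric, that it is enough to control the \emph{diameters} of the paths in a random tree instead of their lengths (Theorem~\ref{thm:straight}).
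\item In Section~\ref{sec:harmonic} we attach to each pair $x,y$ a monotone function of the scale, bounded by $R(x,y)$. Its increments control the difference between the harmonic measures seen from $x$ and from $y$.
\item In Section~\ref{sec:main} we build a random tree for which the cost of each scale is paid by these increments. This proves the main theorem.
\item Section~\ref{sec:applications} has applications to optimal transport and to Laplacians, and discusses the case we leave open, namely $\alpha=1$ and $p\ne2$.
\end{itemize}

\section{Preliminaries}\label{sec:prelim}

\subsection{The $\de_p$ metrics}
Throughout, $G=(V,E,\si)$ is a finite, simple, connected, undirected graph with at least two vertices and positive edge weights $\si$. Let $1<p<\infty$ and $q=p/(p-1)$. Orient the edges arbitrarily, and let $df(e)$ be the increment of $f:V\to\R$ along $e$. Set
\[
\cE(f,\phi):=\sum_{e\in E}\si(e)|df(e)|^{p-2}df(e)\,d\phi(e)=\sum_{z\in V}Lf(z)\phi(z),\qquad \cE(f):=\cE(f,f).
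\]
The second equality defines the $p$-Laplacian $L$. By H\"older's inequality, $|\cE(f,\phi)|\le\cE(f)^{1/q}\cE(\phi)^{1/p}$.

For $x\ne y$, the modulus of the family $\Gamma(x,y)$ of paths from $x$ to $y$ is
\[
\Mod_{p,\si}(\Gamma(x,y))=\min\{\cE(f): f(x)=1,\ f(y)=0\},
\]
see \cite{ABPPW}. By \cite{ACFP}, $\de_p(x,y):=\Mod_{p,\si}(\Gamma(x,y))^{-1/(p-1)}$, with $\de_p(x,x):=0$, is a metric on $V$. By definition,
\begin{equation}\label{eq:morrey}
|f(x)-f(y)|^p\le\de_p(x,y)^{p-1}\cE(f)\qquad\text{for all }f.
\end{equation}

\subsection{Potentials}
For $x\neq o$, take the minimizer with values $1$ at $x$ and $0$ at $o$, and multiply it by $\de_p(o,x)$. The resulting \emph{potential} $g=g^o_x$ satisfies
\[
Lg=\one_x-\one_o,\qquad 0=g(o)\le g\le g(x)=\cE(g)=\de_p(o,x).
\]
We put $g^o_o:=0$. The next lemma is standard.

\begin{lemma}\label{lem:potential}
Fix $o\in V$ and write $g_x=g_x^o$. Let $x,y,z\in V$.
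\begin{itemize}
\item[(a)] If $s\le t$, then $\cE(\min\{\max\{g_x,s\},t\})\le t-s$.
\item[(b)] $|g_x(y)-g_x(z)|\le\de_p(y,z)$.
\item[(c)] $g_x(y)g_y(z)\le g_y(y)g_x(z)$.
\end{itemize}
\end{lemma}
\begin{proof}
If $\psi$ is the truncation in (a), then $d\psi(e)$ lies between $0$ and $dg_x(e)$. So $\cE(\psi)\le\cE(g_x,\psi)=\psi(x)-\psi(o)\le t-s$. For (b), truncate at the values $g_x(y)$ and $g_x(z)$ and use \eqref{eq:morrey}.

For (c), let $u=g_x(y)g_y$, $w=g_y(y)g_x$ and $\phi=(u-w)_+$. Since $\phi$ vanishes at $y$ and $o$, we have $\cE(u,\phi)=0\le\cE(w,\phi)$. But every edge with $d\phi\ne0$ contributes a positive amount to $\cE(u,\phi)-\cE(w,\phi)$. Hence $\phi$ is constant, and so it is zero.
\end{proof}

Among vertices at about the same distance from $o$, the potential $g_x^o$ detects those that are close to $x$.

\begin{lemma}\label{lem:local}
There is $K=K(p)\ge1$ with the following property. Let $h=\de_p(o,\cdot)$ and $b>0$. If $h(z)\le h(x)+b$ and $g^o_x(z)\ge h(x)-b$, then $\de_p(x,z)\le Kb$.
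\end{lemma}
For $p=2$ this follows from \eqref{eq:gromov} below, with $K=3$. The proof for other $p$ is in the Appendix.

\subsection{Connection to random walks}\label{sec:walks}
Let $p=2$ and $R:=\de_2$. We refer to \cite[Chapter 2]{LP} for the facts in this subsection. Potentials are now Gromov products:
\begin{equation}\label{eq:gromov}
g^o_x(z)=(x|z)_o:=\tfrac12\bigl(R(o,x)+R(o,z)-R(x,z)\bigr).
\end{equation}
Consider the random walk on $G$ with transition probabilities proportional to $\si$. For nonempty $B\subset V$, the \emph{harmonic measure} $\mu^z_B$ is the law of the first vertex of $B$ visited by the walk from $z$, time zero included. The harmonic extension of $f|_B$ is $H_Bf(z):=\int f\,d\mu^z_B$. The Green function $\cG_B(a,z)$ is symmetric and nonnegative, vanishes if $z\in B$, and satisfies
\begin{equation}\label{eq:green}
L\cG_B(a,\cdot)=\one_a-\mu^a_B,\qquad f-H_Bf=\sum_{a\notin B}Lf(a)\,\cG_B(a,\cdot).
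\end{equation}
Moreover, $\cG_B(a,a)\le\dist(a,B):=\min_{b\in B}R(a,b)$. For $a\notin B$,
\begin{equation}\label{eq:hit}
\bP_z(\text{the walk visits $a$ before $B$})=\frac{\cG_B(a,z)}{\cG_B(a,a)}.
\end{equation}

\subsection{Random trees and blocking duality}
Let $(V,d)$ be a finite metric space. A \emph{tree on $V$} is any tree $T$ with vertex set $V$. Each edge $\{x,y\}$ of $T$ is given the length $d(x,y)$, and $d_T$ is the resulting path metric. Thus $d\le d_T$ automatically.

\begin{definition}
The \emph{tree distortion} $c(d)$ is the least $C$ for which some random tree $T$ on $V$ satisfies $\bE d_T(x,y)\le Cd(x,y)$ for all $x,y\in V$.
\end{definition}

This quantity is itself the reciprocal of a modulus. In the language of \cite{ACFP}, the trees on $V$ form a family $\cT$ of objects on the complete graph, in which $T$ uses the edge $\{x,y\}$ to the extent $d_T(x,y)$. Then $c(d)\le C$ says that $Cd\in\Dom(\cT)$. Fulkerson's identity $\Dom(\cT)=\BL(\Adm(\cT))$ therefore gives $c(d)=\Mod_{1,d}(\cT)^{-1}$.

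\begin{example}[The cycle]\label{ex:cycle}
On the unweighted $n$-cycle, vertices $k$ hops apart have $R=k(n-k)/n$. Deleting a uniformly random edge gives $\bE d_T\le 2R$. On the other hand, each single tree stretches some pair by a factor of order at least $n$ \cite{RR}.
\end{example}

\section{Random Partitions for the $\de_p$ Metrics}\label{sec:partitions}

In this section $\de=\de_p$, and $B(x,r)$ is a closed $\de$-ball. For a partition $\cP$, we write $\cP(x)$ for the part containing $x$.

\subsection{Padded partitions}

\begin{theorem}\label{thm:padded}
For each $1<p<\infty$ there is $\Lambda=\Lambda(p)\ge1$ with the following property. For every $G$ and $r>0$, there is a random partition $\cP$ of $V$ into sets of $\de_p$-diameter at most $\Lambda r$ such that
\[
\bP\bigl(B(x,r)\subset\cP(x)\bigr)\ge\tfrac18\qquad\text{for all }x\in V.
\]
\end{theorem}

\begin{remark}
We first cut $V$ into layers, as in \cite{KPR}. Each layer is then grounded through conductances defined by a fixed point, in the spirit of Lewis weights \cite{Lewis}. Every vertex chooses a grounded vertex according to where its current leaves the graph. These choices are coupled by exponential clocks, as in \cite{BNS,MPX}.
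\end{remark}

\begin{proof}
Fix $o\in V$ and let $h=\de(o,\cdot)$. Divide $\R$ into intervals of length $4r$ with a uniformly random shift, and call their nonempty preimages under $h$ \emph{layers}. With probability at least $1/2$, the ball $B(x,r)$ lies in one layer. So it suffices to partition a fixed layer $S$ in such a way that, for each $x\in S$, the set $B(x,r)\cap S$ lies in one part with probability at least $1/4$.

Choose $N=N(p)>1$ with $\bigl(\frac{N+1}{N-1}\bigr)^{p-1}\le\sqrt2$. With $K$ as in Lemma~\ref{lem:local}, put
\[
M:=\bigl((1+2^qK)N+4K\bigr)r.
\]

\emph{Grounding.} For $\kappa\in[0,M^{1-p}]^S$ and $x\in S$, let
\[
c_x(\kappa):=\min\Bigl\{\cE(f)+\sum_{z\in S}\kappa(z)f(z)^p:\ f\in[0,1]^V,\ f(x)=1\Bigr\}.
\]
This is continuous in $\kappa$, and $c_x(\kappa)\ge\kappa(x)$. So the map
\[
\kappa\longmapsto\bigl((\kappa(x)+M^{1-p}-c_x(\kappa))_+\bigr)_{x\in S}
\]
sends the cube to itself, and has a fixed point $\kappa$ by Brouwer's theorem. There $c_x(\kappa)\ge M^{1-p}$ for all $x\in S$, with equality if $\kappa(x)>0$. Also $\kappa\ne0$, because $c_x(0)=0$.

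Form a graph $G'$ by adding a vertex $\partial$, joined to each $z$ with $\kappa(z)>0$ by an edge of weight $\kappa(z)$. Its metric $\de'$ satisfies $\de'\le\de$ on $V$. For $x\in S$,
\begin{equation}\label{eq:ground}
s(x):=\de'(x,\partial)=c_x(\kappa)^{-1/(p-1)}\le M,\quad\text{with equality if }\kappa(x)>0.
\end{equation}
Let $f_x$ be the potential $g^\partial_x$ in $G'$, and put $\omega_x(z):=\kappa(z)f_x(z)^{p-1}$. This is a probability measure on $S$, since its total mass is $-Lf_x(\partial)=1$.

\emph{The measure $\omega_x$ stays near $x$.} Let $b:=\max\{4r,2^qs(x)\}\le2^qM$, and consider the function $\psi:=(g^o_x-h(x)+b)_+$ on $G$. Then $0\le\psi\le\psi(x)=b$, and $\cE(\psi)\le b$ by Lemma~\ref{lem:potential}(a). By Lemma~\ref{lem:local}, $\psi$ vanishes on $S\setminus B(x,Kb)$. Set $\psi(\partial)=0$ and test the equation for $f_x$ against $\psi$. With $\cE$ still denoting the energy in $G$, this gives
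\[
b-\sum_{z\in S}\omega_x(z)\psi(z)=\cE(f_x,\psi)\le s(x)^{1/q}b^{1/p}\le\frac b2.
\]
Therefore
\begin{equation}\label{eq:near}
\omega_x\bigl(B(x,Kb)\bigr)\ge\tfrac12.
\end{equation}
In particular, some $z\in B(x,Kb)\cap S$ has $\kappa(z)>0$. By \eqref{eq:ground},
\[
M=s(z)\le s(x)+Kb\le(1+2^qK)s(x)+4Kr.
\]
Thus $s(x)\ge Nr$ for all $x\in S$.

\emph{Nearby vertices have comparable measures.} Let $x,y\in S$ with $\de(x,y)\le r$. Then $f_y(y)=s(y)\le s(x)+r$, while $f_x(y)\ge s(x)-r$ by Lemma~\ref{lem:potential}(b) in $G'$. Part (c) of that lemma gives $f_y\le\frac{N+1}{N-1}f_x$. By symmetry,
\begin{equation}\label{eq:harnack}
\omega_x/\sqrt2\le\omega_y\le\sqrt2\,\omega_x.
\end{equation}

\emph{The partition.} Let $(\xi_z)_{z\in S}$ be independent exponential variables of mean one. Label each $y\in S$ by the vertex $z$ that minimizes $\xi_z/\omega_y(z)\in(0,\infty]$. For each $z$, the vertices with label $z$ that lie within distance $2^qKM+r$ of $z$ form one part. All remaining vertices are singletons. The diameters are at most $2(2^qKM+r)=:\Lambda r$.

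Fix $x\in S$. The event that $2\xi_z/\omega_x(z)<\xi_w/\omega_x(w)$ for all $w\ne z$ has probability $\omega_x(z)/(2-\omega_x(z))\ge\omega_x(z)/2$. On this event all of $B(x,r)\cap S$ has label $z$, by \eqref{eq:harnack}. These events are disjoint. Summing over $z\in B(x,Kb)\cap S$ and using \eqref{eq:near} gives the required probability $1/4$.
\end{proof}

Padding is converted into a Lipschitz estimate by a standard argument; compare \cite{LN}. It will be important that the estimate can be made in a pseudometric that is much smaller than $\de$.

\begin{lemma}\label{lem:separate}
Let $S\subset V$ and $r,\tau>0$. Let $d'$ be a pseudometric on $S$ such that $d'(x,y)\le2\tau$ implies $\de(x,y)\le r$. Then there is a random partition $\cQ$ of $S$ into sets of $\de$-diameter at most $\Lambda r$ such that
\[
\bP\bigl(\cQ(x)\ne\cQ(y)\bigr)\le 8d'(x,y)/\tau\qquad\text{for all }x,y\in S.
\]
\end{lemma}
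\begin{proof}
Perform independent rounds. In each round, sample $\cP$ from Theorem~\ref{thm:padded}, and let $Z=\{z\in S:B(z,r)\subset\cP(z)\}$. Choose $t$ uniformly in $[0,\tau]$, and \emph{capture} the points within $d'$-distance $t$ of $Z$. Two points are in the same part of $\cQ$ if they are first captured in the same round and lie in the same part of that round's partition.

We may assume $d'(x,y)\le\tau$. If both points are captured in a round, then both are within $d'$-distance $2\tau$ of one point $z\in Z$, so both lie in $\cP(z)$. Hence $\cQ$ separates them only if the first round that captures either of them captures exactly one. A round captures exactly one with probability at most $d'(x,y)/\tau$, and at least one with probability at least $1/8$.
\end{proof}

\subsection{Embedding the modulus metrics}

\begin{theorem}\label{thm:snowflake}
Let $1<p<\infty$ and $0<\alpha<1$. For every $G$ there is a random ultrametric $u$ on $V$ such that
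\[
\de_p^\alpha\le u\qquad\text{and}\qquad \bE u\le\frac{C(p)}{\alpha(1-\alpha)}\,\de_p^\alpha.
\]
In particular, the modulus metric $\Mod_{p,\si}(\Gamma(x,y))^{-1/p}=\de_p(x,y)^{1/q}$ embeds into $\ell_1$ with distortion depending only on $p$.
\end{theorem}
\begin{proof}
For each $k\in\Z$, Lemma~\ref{lem:separate} with $d'=\de$ gives a partition $\cQ_k$ of $V$ with diameters at most $2^k$, which separates $x$ and $y$ with probability at most $16\Lambda2^{-k}\de(x,y)$. Take $\cQ_k=\{V\}$ when $2^k\ge\diam V$. For $x\ne y$ let $u(x,y)=2^{\alpha(k+1)}$, where $k$ is the largest index for which $\cQ_k$ separates $x$ and $y$. This is an ultrametric that dominates $\de^\alpha$, and
\[
\bE u(x,y)\le\sum_{k\in\Z}2^{\alpha(k+1)}\min\{1,16\Lambda2^{-k}\de(x,y)\}.
\]
Splitting the sum at $2^k=\de(x,y)$ gives the bound. Finally, finite ultrametrics, and hence their averages, embed isometrically into $\ell_1$.
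\end{proof}

\section{Straightening a Tree}\label{sec:straight}

Let $(V,d)$ be any finite metric space. For a tree $U$ on $V$, let $D_U(x,y)$ be the $d$-diameter of the set of vertices on the path from $x$ to $y$ in $U$. This can be far smaller than the length $d_U(x,y)$.

\begin{theorem}\label{thm:straight}
For every tree $U$ on $V$ there is a random tree $T$ on $V$ such that $\bE d_T(x,y)\le504\,D_U(x,y)$ for all $x,y\in V$.
\end{theorem}

\begin{remark}
When $U$ is a path, this is close to the embedding of outerplanar graphs in \cite{GNRS}. A related result for doubling trees of bounded turning is that their Lipschitz-free spaces are isomorphic to $L^1$-spaces \cite{FG}. We need a bound with no doubling assumption.
\end{remark}

\begin{proof}
Root $U$. Moving away from the root, we join each vertex to one of its ancestors. Usually this is its parent, but when the expected length of a recent stretch has become too large, we take a shortcut with a small probability.

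Let $x_0,x_1,\dots$ be a path in $U$ starting at the root. Everything defined at step $i$ will depend only on $x_0,\dots,x_i$ and on independent coins attached to these vertices. So the definitions for different paths are consistent. Write $D(m,i):=\diam\{x_m,\dots,x_i\}$ and $\ell_i:=d(x_{i-1},x_i)$.

\emph{Windows.} For $k\in\Z$ set $r_k(0)=0$. Let $r_k(i)=r_k(i-1)$ if $D(r_k(i-1),i)\le2^{k+1}$. Otherwise let $r_k(i)$ be the least $m\le i$ with $D(m,i)\le2^k$. Then $r_k(i)$ is nondecreasing in $i$, and by induction
\begin{equation}\label{eq:window}
D(r_k(i),i)\le2^{k+1},\qquad D(m,i)\le2^k\ \Longrightarrow\ r_k(i)\le m.
\end{equation}
Hence $r_{k+1}(i)\le r_k(i)$. Also, if $D(m,n)\le2^k$, then $r_k$ changes at most once during the steps $m<i\le n$. Indeed, after a change at step $i$ we have $D(r_k(i),n)\le2^k+2^k$.

\emph{The tree.} Each index $i\ge1$ receives a label $a_i\in\{0,\dots,i-1\}$ and a weight $w_i\ge D(a_i,i)$. Given deterministic numbers $k_i$ and $\pi_i$, to be specified below, let
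\[
(a_i,w_i):=\begin{cases}
(r_{k_i}(i),\,2^{k_i+1})&\text{with probability $\pi_i$ (a \emph{shortcut})},\\
(i-1,\,\ell_i)&\text{otherwise}.
\end{cases}
\]
Put $a_0=-1$. In $T$, join $x_i$ to $x_b$, where $b<i$ is the last index with $a_b<a_i$. Since $a_{a_i}<a_i$, we have $b\ge a_i$. So this edge has length at most $w_i$.

Say that $l\le i$ is \emph{alive at time $i$} if $a_l<a_{l'}$ for all $l<l'\le i$. These are exactly the indices on the path in $T$ from $x_i$ to the root. Step $i$ \emph{kills} the previously alive indices whose label is at least $a_i$, and only a shortcut can kill anything. For $s\ge0$ let
\[
S_i(s):=\bE\sum\{w_l:\ l\text{ is alive at time }i,\ a_l\ge s\}.
\]
This is nonincreasing in $s$, and zero for $s\ge i$.

\emph{The probabilities.} Put $S'_i(s):=S_{i-1}(s)+\ell_i$ for $s<i$, and $S_i'(i):=0$. Let $k_i$ be the least $k$ with
\[
S'_i(r_k(i))>6\cdot2^k.
\]
The set of such $k$ is bounded below, since $r_k(i)=i$ when $2^{k+1}<\ell_i$. If it is empty, put $k_i=\infty$ and $\pi_i=0$, so that $S_i=S_i'$. Otherwise write $k=k_i$ and $r=r_k(i)$. Then $r<i$ and $\ell_i\le2^{k+1}$, and we put
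\begin{equation}\label{eq:pi}
\pi_i:=\frac{\ell_i}{S'_i(r)-2^{k+1}}\le\frac{\ell_i}{2^{k+2}}\le\frac12.
\end{equation}
Since the coin at step $i$ is independent of the earlier ones,
\begin{equation}\label{eq:update}
S_i(s)=\begin{cases}
S'_i(s)-\pi_i\bigl(S_i'(r)-2^{k+1}\bigr)=S_{i-1}(s)&\text{if }s\le r,\\
(1-\pi_i)S'_i(s)&\text{if }r<s\le i.
\end{cases}
\end{equation}

We draw two conclusions. First, by induction on $i$,
\begin{equation}\label{eq:invariant}
S_i(r_j(i))\le6\cdot2^j\qquad\text{for all }j\in\Z.
\end{equation}
For $j<k_i$ this holds because $S_i\le S_i'$. For $j\ge k_i$ we have $r_j(i)\le r$, so $S_i(r_j(i))=S_{i-1}(r_j(i))\le S_{i-1}(r_j(i-1))$. Second, whenever $r_j(i)<i$,
\begin{equation}\label{eq:increment}
S_i(r_j(i))-S_{i-1}(r_j(i))\ge\tfrac14\ell_i\one_{\{k_i>j\}}.
\end{equation}
This is clear if $k_i\le j$ or $k_i=\infty$. If $j<k=k_i<\infty$, then $S'_i(r_j(i))\le6\cdot2^j<S_i'(r)$, so $r_j(i)>r$. By \eqref{eq:pi} and \eqref{eq:update}, the increment is then at least $\ell_i-6\cdot2^j\ell_i/2^{k+2}\ge\ell_i/4$.

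\emph{The stretch.} Let $m<n$, and choose $j$ with $2^{j-1}<D(m,n)\le2^j$. For $m<i\le n$ we have $r_j(i)\le m$, and these steps form at most two intervals on which $r_j$ is constant. Summing \eqref{eq:increment} over each interval and using \eqref{eq:invariant}, we get
\begin{equation}\label{eq:long}
\sum_{m<i\le n,\ k_i>j}\ell_i\le48\cdot2^j.
\end{equation}

The distance $d_T(x_m,x_n)$ is at most the total weight of the indices alive at exactly one of the times $m$ and $n$. Let $s=r_j(m)$. Since $D(s,n)\le2^{j+2}$, we have $s\ge r_{j+2}(n)$. So the indices with label at least $s$ contribute at most $S_m(s)+S_n(s)\le30\cdot2^j$ in expectation.

Any other contributing index was created or killed at a step $m<i\le n$ with $a_i<s$. Such a step is a shortcut with $k_i>j$. A shortcut at step $i$ creates weight $2^{k_i+1}$, and kills expected weight $S_{i-1}(r_{k_i}(i))\le6\cdot2^{k_i}$. Multiplying by $\pi_i$ gives at most $2\ell_i$. By \eqref{eq:long}, we conclude that
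\[
\bE d_T(x_m,x_n)\le(30+96)2^j\le252\,D(m,n).
\]
For a general pair $x,y$, apply this to the two paths from their last common ancestor in $U$.
\end{proof}

\section{Harmonic Measure Across Scales}\label{sec:harmonic}

From now on $p=2$. Fix a vertex $o$ once and for all, and call $h:=R(o,\cdot)$ the \emph{height}. We begin with a first moment bound.

\begin{lemma}\label{lem:moment}
Let $a\in A\subset V$, and suppose that $R(a,z)\le R(a,x)$ for all $z\in A$. Then $\int R(x,z)\,d\mu^x_A(z)\le2\dist(x,A)$.
\end{lemma}
\begin{proof}
The function $f=(a|\cdot)_x$ satisfies $f(z)\ge R(x,z)/2$ on $A$, $f(x)=0$, and $Lf=\one_a-\one_x$. By \eqref{eq:green}, $H_Af(x)=\cG_A(x,x)\le\dist(x,A)$.
\end{proof}

\subsection{A monotone quantity}
Fix distinct vertices $x,y$, and put
\[
\Delta:=R(x,y),\qquad v:=(y|\cdot)_x.
\]
Thus $0\le v\le\Delta$ and $Lv=\one_y-\one_x$. For $s\ge\Delta$, the set
\[
B_s:=\{z\in V:(o|z)_x\le s\}
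\]
contains $x$ and $y$. So $v$ is a martingale along the walk stopped on $B_s$. Define
\[
\ep(a,s):=\int|v(z)-v(a)|\,d\mu^a_{B_s}(z),\qquad
\Phi(s):=\iint|v(z)-v(z')|\,d\mu^o_{B_s}(z)\,d\mu^o_{B_s}(z').
\]
Both take values in $[0,\Delta]$. Since $B_s$ increases with $s$, Jensen's inequality shows that $\Phi$ is nonincreasing. We set $\Phi(s):=\Phi(\Delta)$ for $0<s<\Delta$.

Call a vertex $a\ne x$ \emph{low} if $h(a)\le h(x)$. In that case $(o|a)_x\ge R(x,a)/2$. Lemma~\ref{lem:potential}(c) says that $(o|a)_x(a|z)_x\le R(x,a)(o|z)_x$, so $(a|\cdot)_x\le2s$ on $B_s$. Applying \eqref{eq:green} to $(a|\cdot)_x$, we find that every low $a$ satisfies
\begin{equation}\label{eq:greenlower}
\cG_{B_s}(a,z)\ge(a|z)_x-2s\qquad\text{for all }z\in V.
\end{equation}

Our construction will use a different low vertex $a$ at each scale, and its cost will be measured by $\ep(a,s)$. The next proposition is the key estimate: all of these costs are charged to one function $\Phi$, which does not depend on $a$.

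\begin{proposition}\label{prop:key}
If $a$ is low, $\Delta\le s\le R(x,a)/8$, and $t\ge R(x,a)$, then
\[
\ep(a,s)\le16\bigl(\Phi(s)-\Phi(t)\bigr).
\]
\end{proposition}
\begin{remark}
Related monotone quantities are used to bound the total movement in averaging dynamics \cite{HT}.
\end{remark}
\begin{proof}
Since $R(x,a)/2\le(o|a)_x\le R(x,a)$, we have $a\in B_t\setminus B_s$. By \eqref{eq:hit} and \eqref{eq:greenlower}, the walk from $o$ visits $a$ before $B_s$ with probability at least
\[
\frac{(a|o)_x-2s}{R(x,a)}\ge\frac14.
\]
Run two independent walks from $o$. Stop each of them first on $B_t$, then on $B_s\cup\{a\}$, and then on $B_s$. Let $M_1,M_2,M_3$ be the differences between the values of $v$ at the two walks at these three stages. This is a martingale, so $(|M_i|)$ is a submartingale, with $\bE|M_1|=\Phi(t)$ and $\bE|M_3|=\Phi(s)$.

With probability at least $1/16$, both walks are at $a$ at the second stage. On this event $M_2=0$, while the conditional expectation of $|M_3|$ is
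\[
\iint|v(z)-v(z')|\,d\mu^a_{B_s}(z)\,d\mu^a_{B_s}(z')\ge\ep(a,s),
\]
by Jensen's inequality in $z'$. Hence $\bE|M_3|\ge\bE|M_2|+\ep(a,s)/16$, and $\bE|M_2|\ge\bE|M_1|$.
\end{proof}

\subsection{Comparing $x$ and $y$ from a distance}

\begin{lemma}\label{lem:compare}
Let $a$ be low and $s\ge\Delta$.
\begin{itemize}
\item[(a)] If $(a|z)_x\ge4s$, then
\[
|v(z)-v(a)|\le\frac{2R(x,z)}{(a|z)_x}\,\ep(a,s).
\]
\item[(b)] Let $a\in A\subset V$. Suppose that $R(a,z)\le R(a,x)$ for all $z\in A$, and that $\dist(x,A)\ge8s$. Then
\[
\sum_{z\in A}R(x,z)\,|\mu^x_A(z)-\mu^y_A(z)|\le20\,\ep(a,s).
\]
\end{itemize}
\end{lemma}
\begin{proof}
Write $\psi=\cG_{B_s}(a,\cdot)$ and $\ep=\ep(a,s)$.

(a) By \eqref{eq:greenlower}, $\psi(z)\ge(a|z)_x/2>0$, so $z\notin B_s$. By \eqref{eq:hit} and the symmetry of the Green function, the walk from $a$ visits $z$ before $B_s$ with probability at least $(a|z)_x/(2R(x,z))$. Optional stopping for the submartingale $|v-v(a)|$ shows that this probability times $|v(z)-v(a)|$ is at most $\ep$.

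(b) Each $z\in A$ has $(a|z)_x\ge R(x,z)/2\ge4s$. So, by \eqref{eq:greenlower} and (a),
\[
\psi(z)\ge\tfrac14R(x,z)\qquad\text{and}\qquad|v(z)-v(a)|\le4\ep\qquad\text{for }z\in A.
\]
Let $\phi:=v-H_Av$. Then $\phi$ vanishes on $A$, and $|\phi|\le|v-v(a)|+4\ep$ everywhere. Note that $x,y\notin A$. By \eqref{eq:green}, $\phi=\cG_A(y,\cdot)-\cG_A(x,\cdot)$. Thus $\phi$ is harmonic off $A\cup\{x,y\}$, and there $-L|\phi|\ge0$. For $z\in A$,
\[
-L|\phi|(z)=\sum_{w\sim z}\si(\{z,w\})|\phi(w)|\ge|L\phi(z)|=|\mu^x_A(z)-\mu^y_A(z)|.
\]
Since $\psi\ge0$ and $\psi(x)=\psi(y)=0$, it follows that
\[
\sum_{z\in A}\psi(z)|\mu^x_A(z)-\mu^y_A(z)|\le-\sum_V\psi\,L|\phi|=-\sum_V|\phi|\,L\psi=\int|\phi|\,d\mu^a_{B_s}\le5\ep.
\]
The last equality uses \eqref{eq:green} and $\phi(a)=0$.
\end{proof}

\section{Effective Resistance and Random Trees}\label{sec:main}

\begin{theorem}\label{thm:main}
There is a universal constant $C$ with the following property. For every finite connected weighted graph $G=(V,E,\si)$, with effective resistance $R$, there is a random tree $T$ on $V$ such that
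\[
R(x,y)\le d_T(x,y)\qquad\text{and}\qquad\bE d_T(x,y)\le C\,R(x,y)\qquad\text{for all }x,y\in V.
\]
\end{theorem}

\begin{remark}
Randomness is necessary, by Example~\ref{ex:cycle}. Moreover, $T$ cannot be required to be a subgraph of $G$. In the $n\times n$ grid every edge has resistance comparable to $1$, whereas in any spanning tree the average distance between grid neighbors is of order at least $\log n$ \cite{AKPW}. In particular, the uniform spanning tree does not work.
\end{remark}

\begin{remark}
It is known that $R$ embeds isometrically into $\ell_1$, by Kirchhoff's formula in terms of spanning forests with two components. This gives no bound on $c(R)$, as the shortest-path metric of the grid shows.
\end{remark}

By Theorem~\ref{thm:straight}, it is enough to find a random tree $U$ on $V$ with
\begin{equation}\label{eq:goal}
\bE D_U(x,y)\lesssim R(x,y)\qquad\text{for all }x,y\in V.
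\end{equation}
Here and below, $\lesssim$ hides universal constants. One such constant is $\theta:=1/(20\Lambda)$, where $\Lambda=\Lambda(2)$ comes from Theorem~\ref{thm:padded}.

\subsection{The construction}
Order $V$ by height, breaking ties in a fixed way. The \emph{base} of a nonempty set $W\subset V$ is its first vertex $a$ in this order, and its \emph{radius} is $\max_{z\in W}R(a,z)$. For each $W$ of radius at most $t$, we define a random tree $U(W,t)$ on $W$. Resistances and harmonic measures always refer to the whole graph $G$.

If $W$ is a single vertex there is nothing to do. Otherwise let $a$ be its base, and put $\tau:=\theta t$. The following three steps use independent randomness.

\begin{itemize}
\item[(1)] {\it The core.} Choose $\lambda$ uniformly in $[t-2\tau,t-\tau]$, and let
\[
A:=\{z\in W:R(a,z)\le\lambda\}.
\]
\item[(2)] {\it The anchors.} Take independent exponential variables $(\xi_z)_{z\in W}$ of mean one. For $x\in W$, let $\pi(x)$ be the vertex $z\in A$ that minimizes $\xi_z/\mu^x_A(z)$. Given $\lambda$, it has law $\mu^x_A$. In particular, $\pi(x)=x$ on $A$.
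\item[(3)] {\it The outer partition.} On $S:=\{z\in W:R(a,z)>t-2\tau\}$, define the pseudometric
\[
d'(x,y):=\max_{z\in W}\bigl|\min\{(x|z)_a,\,t-3\tau\}-\min\{(y|z)_a,\,t-3\tau\}\bigr|.
\]
If $d'(x,y)\le2\tau$, then the choice $z=x$ gives $(x|y)_a\ge t-5\tau$, so $R(x,y)\le10\tau$. Let $\cQ$ be the partition of $S$ given by Lemma~\ref{lem:separate} with $r=10\tau$. Its parts have diameter at most $10\Lambda\tau=t/2$.
\end{itemize}

The \emph{pieces} of $W$ are $A$ and the nonempty sets
\[
\{x\in Q\setminus A:\pi(x)=z\},\qquad Q\in\cQ,\ z\in A.
\]
They partition $W$. Each has radius at most $(1-\theta)t$, since $A$ has base $a$ and the other pieces have diameter at most $t/2$. Given the three steps, sample the trees $U(P,(1-\theta)t)$ independently for all pieces $P$. For each piece $P\ne A$, with anchor $z$, add an edge from $z$ to a vertex of $P$ nearest to $z$. The result is the tree $U(W,t)$. The recursion ends, because a set of sufficiently small radius is a single vertex.

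Attaching outer pieces to a central ball follows the pattern of the star decomposition of \cite{EEST}. The anchors are sampled as in \cite{KT,BNS}.

\subsection{The cost of one step}
Fix distinct $x,y\in W$, and use the notation of Section~\ref{sec:harmonic} for this pair. Let $F$ be the event that $x$ and $y$ lie in different pieces of $W$. Let $F_1$ be the event that they both lie in $S$ and are separated by $\cQ$, and let $F_2:=F\setminus F_1$. Put
\[
Z:=\Delta+R(x,\pi(x))+R(y,\pi(y)),\qquad s_j:=2^{-j}\tau/8\quad(j\ge0).
\]
If $\Delta\le\tau/8$ and $R(a,x)\le t-3\tau$, then $x,y\in A$, so $F$ does not occur. The main case is therefore
\begin{equation}\label{eq:maincase}
\Delta\le\tau/8\qquad\text{and}\qquad R(a,x)>t-3\tau.
\end{equation}
In this case $a$ is low, and $R(a,x)\ge t/2$.

\begin{lemma}\label{lem:step}
Assume \eqref{eq:maincase}. Then $\bP(F_1)\lesssim\ep(a,s_0)/t$, and for $\gamma\in\{0,\frac12\}$,
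\begin{equation}\label{eq:step}
\bE\bigl[(Z/t)^\gamma;F_2\bigr]\lesssim(\Delta/t)^{1+\gamma}+\frac1t\sum_{j\ge0:\ s_j\ge\Delta}2^{-\gamma j}\ep(a,s_j).
\end{equation}
\end{lemma}
\begin{proof}
For the first claim we may assume $x,y\in S$. By \eqref{eq:gromov},
\[
(x|z)_a-(y|z)_a=v(a)-v(z).
\]
If $z$ contributes a nonzero term to $d'(x,y)$, then $(x|z)_a<t-3\tau+\Delta$. Hence
\[
(a|z)_x=R(a,x)-(x|z)_a\ge\tau-\Delta\ge4s_0.
\]
Since $R(x,z)\le2t$, Lemma~\ref{lem:compare}(a) gives $d'(x,y)\le8\theta^{-1}\ep(a,s_0)$. Now apply Lemma~\ref{lem:separate}.

For \eqref{eq:step} we condition on $\lambda$, which determines $A$ and $u:=\dist(x,A)$. Note that $R(a,x)-\lambda\le u$.

\emph{The case $u<16\Delta$.} The event $F_2$ is possible only if $x$ or $y$ lies outside $A$. Then $-\Delta<R(a,x)-\lambda<16\Delta$, and these values of $\lambda$ have probability at most $17\Delta/\tau$. Apply Lemma~\ref{lem:moment} to whichever of $x,y$ lie outside $A$. This gives
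\[
\bE[Z\mid\lambda]\le\Delta+2u+2(u+\Delta)\lesssim\Delta.
\]
By Jensen's inequality, this case contributes $\lesssim(\Delta/t)^{1+\gamma}$.

\emph{The case $u\ge16\Delta$.} Now $x,y\in S\setminus A$, so $F_2$ implies $\pi(x)\ne\pi(y)$. Let $j=j(\lambda)\ge0$ be the least index with $8s_j\le u$. Then $s_j\ge\Delta$. If $j\ge1$, then $0<R(a,x)-\lambda\le u<16s_j$. So each value $j\ge0$ occurs with probability at most $2^{1-j}$.

Write $\nu=\mu^x_A-\mu^y_A$ and $N=\sum_{z\in A}R(x,z)|\nu(z)|$. Then $\|\nu\|_1\le N/u$, and $N\le20\ep(a,s_j)$ by Lemma~\ref{lem:compare}(b). If both measures charge $z$, then
\begin{align*}
\bP\bigl(\pi(x)=\pi(y)=z\mid\lambda\bigr)
&=\Bigl(\sum_{w\in A}\max\Bigl\{\frac{\mu^x_A(w)}{\mu^x_A(z)},\frac{\mu^y_A(w)}{\mu^y_A(z)}\Bigr\}\Bigr)^{-1}\\
&\ge\frac{\min\{\mu^x_A(z),\mu^y_A(z)\}}{1+\|\nu\|_1}.
\end{align*}
The lower bound is trivial for the other $z$. So each of the events $\{\pi(x)=z\ne\pi(y)\}$ and $\{\pi(y)=z\ne\pi(x)\}$ has conditional probability at most $|\nu(z)|+\|\nu\|_1\mu^x_A(z)$. Since $Z\le2R(x,\pi(x))+2R(x,\pi(y))$, Lemma~\ref{lem:moment} gives
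\[
\bE[Z;F_2\mid\lambda]\le4\bigl(N+2u\|\nu\|_1\bigr)\le12N\lesssim\ep(a,s_j).
\]
Finally, $Z\ge u\ge2^{-j}\tau$, and so
\[
\bE[(Z/t)^\gamma;F_2\mid\lambda]\lesssim2^{(1-\gamma)j}\,\ep(a,s_j)/t.
\]
Multiply by $2^{1-j}$ and sum over $j$.
\end{proof}

\subsection{Summing over the scales}
We use Lemma~\ref{lem:step} twice. The first use gives a rough bound.

\begin{lemma}\label{lem:rough}
If $W$ has radius at most $t$, then $\bE D_{U(W,t)}(x,y)\lesssim\sqrt{tR(x,y)}$ for all $x,y\in W$.
\end{lemma}
\begin{proof}
Let $x\neq y$. Under \eqref{eq:maincase}, Lemma~\ref{lem:step} with $\gamma=0$ and $\ep\le\Delta$ gives
\[
\bP(F)\lesssim\frac\Delta t\log\frac t\Delta\lesssim\sqrt{\Delta/t}.
\]
The bound $\bP(F)\lesssim\sqrt{\Delta/t}$ is trivial when \eqref{eq:maincase} fails. Let $t_k=(1-\theta)^kt$. If $x$ and $y$ are first separated in the step with parameter $t_k$, then the path between them stays in a set of radius at most $t_k$. So its expected diameter is $\lesssim\sum_{k\ge0}t_k\sqrt{\Delta/t_k}\lesssim\sqrt{t\Delta}$.
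\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Fix $x\ne y$. Let $W$ be any set of radius at most $t$ containing them, and write $D=D_{U(W,t)}(x,y)$. Always $D\le2t$. We claim that, if $\Delta\le\theta t/8$, then
\begin{equation}\label{eq:cost}
\bE[D;F]\lesssim\Delta\sqrt{\Delta/t}+\sum_{j\ge0}2^{-j/2}\bigl(\Phi(2^{-j-3}\theta t)-\Phi(t)\bigr).
\end{equation}

We may assume \eqref{eq:maincase}. Condition on steps (1)--(3) for $W$. If $x\notin A$, let $x'$ be the vertex of its piece that is joined to $\pi(x)$, and otherwise let $x'=x$. Define $y'$ in the same way. The path from $x$ to $y$ is contained in the union of the paths between consecutive terms of
\[
x,\quad x',\quad \pi(x),\quad \pi(y),\quad y',\quad y.
\]
By the choice of $x'$ and $y'$, consecutive terms are at distance at most $2Z$, and $Z\le5t$. Each of these five paths is either a single edge or a path inside one piece. Lemma~\ref{lem:rough}, applied to the pieces, shows that the conditional expectation of $D$ is $\lesssim\sqrt{tZ}$. Therefore, by Lemma~\ref{lem:step} with $\gamma=\frac12$,
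\[
\bE[D;F]\lesssim t\,\bP(F_1)+t\,\bE\bigl[\sqrt{Z/t};F_2\bigr]\lesssim\Delta\sqrt{\Delta/t}+\sum_{j\ge0:\ s_j\ge\Delta}2^{-j/2}\ep(a,s_j).
\]
Since $8s_j\le\tau\le R(x,a)\le t$, Proposition~\ref{prop:key} applies to each term. This proves \eqref{eq:cost}.

Now take $U=U(V,t_0)$ with $t_0=\max h$, and put $t_k=(1-\theta)^kt_0$. Split $\bE D_U(x,y)$ according to the step $k$ at which $x$ and $y$ are first separated. The steps with $t_k<8\Delta/\theta$ contribute at most the sum of the corresponding $2t_k$, which is $\lesssim\Delta$.

For each other step, condition on the piece $W$ that contains $x$ and $y$ at that time, and apply \eqref{eq:cost}. Its right-hand side does not depend on $W$. The terms $\Delta\sqrt{\Delta/t_k}$ form a geometric series with sum $\lesssim\Delta$. For fixed $j$, each positive number lies in $\lesssim j+1$ of the intervals $[2^{-j-3}\theta t_k,\,t_k]$. Since $\Phi$ is monotone with values in $[0,\Delta]$,
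\[
\sum_{k\ge0}\bigl(\Phi(2^{-j-3}\theta t_k)-\Phi(t_k)\bigr)\lesssim(j+1)\Delta.
\]
Altogether,
\[
\bE D_U(x,y)\lesssim\Delta+\sum_{j\ge0}2^{-j/2}(j+1)\Delta\lesssim R(x,y).
\]
This is \eqref{eq:goal}. Applying Theorem~\ref{thm:straight} conditionally on $U$ completes the proof.
\end{proof}

\section{Optimal Transport and Laplacians}\label{sec:applications}

In this section $C$ is the constant of Theorem~\ref{thm:main}. Let $d$ be a metric on $V$, and let $\nu\in\R^V$ have sum zero. The \emph{transportation cost} of $\nu$ is
\[
\|\nu\|_d:=\min\Bigl\{\sum_{x,y}m(x,y)d(x,y):\ m\ge0,\ \sum_{x,y}m(x,y)(\one_x-\one_y)=\nu\Bigr\}.
\]
For the shortest-path metric of the planar grid, this norm does not embed into $\ell_1$ with bounded distortion \cite{NS}. For effective resistance it does, on every graph. The deduction from random trees is due to Charikar \cite{Charikar}.

\begin{corollary}\label{cor:transport}
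For every $G$ there is a linear map $J$ into $\ell_1$ such that $\|\nu\|_R\le\|J\nu\|_1\le C\|\nu\|_R$ for all $\nu\in\R^V$ with sum zero.
\end{corollary}
\begin{proof}
For an edge $e$ of a tree $T$, let $V_{T,e}$ be one of the two components of $T-e$. Then $\|\nu\|_{d_T}=\sum_{e\in T}R(e)|\nu(V_{T,e})|$. Let $J\nu$ have coordinates $\bP(T)R(e)\nu(V_{T,e})$, so that $\|J\nu\|_1=\bE\|\nu\|_{d_T}$. The lower bound follows from $R\le d_T$. For the upper bound, use in every tree a plan $m$ that is optimal for $R$.
\end{proof}

Every finite subset of a resistance metric space in the sense of Kigami \cite{Kigami} carries the effective resistance of a finite network. So Theorem~\ref{thm:main} and Corollary~\ref{cor:transport} hold for all finite subsets of all such spaces, with the same constant.

The next statement is the form that Theorem~\ref{thm:main} takes on the other side of blocking duality. Let $L_G$ be the Laplacian of $G$, and let $L_T$ be the Laplacian of a tree $T$ on $V$ with conductances $1/R(e)$. We write $L^+$ for the pseudoinverse.

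\begin{corollary}
For all demands $w:V\times V\to[0,\infty)$ there is a tree $T$ on $V$ with
\[
\sum_{x,y}w(x,y)d_T(x,y)\le C\sum_{x,y}w(x,y)R(x,y).
\]
In particular, there is a tree $T$ on $V$ with
\[
\tr(L_G^+L_T)=|V|-1\qquad\text{and}\qquad\tr(L_T^+L_G)\le C(|V|-1).
\]
\end{corollary}
\begin{proof}
The first inequality holds on average. For the second claim, take $w=\si$ on the edges and $w=0$ elsewhere. We have $\tr(L_T^+L_G)=\sum_{e\in E}\si(e)d_T(e)$, and $\sum_{e\in E}\si(e)R(e)=\tr(L_G^+L_G)=|V|-1$. Finally, each edge of $T$ contributes $1$ to $\tr(L_G^+L_T)$.
\end{proof}

We have not determined whether $c(\de_p)$ is bounded in terms of $p$ alone when $p\ne2$. Sections~\ref{sec:partitions} and~\ref{sec:straight} apply to every $p$, but Section~\ref{sec:harmonic} uses the linearity of the Laplacian. Any such bound must grow at least linearly in $p$. Indeed, let $G$ be unweighted, with shortest-path metric $d$. Applying \eqref{eq:morrey} to $d(x,\cdot)$ gives $\de_p\ge|E|^{-1/(p-1)}d$, while $\de_p\le d$ by the triangle inequality. So $d/2\le\de_p\le d$ once $p\ge1+\log_2|E|$. For expanders of bounded degree, $c(d)$ is of order $\log|E|$ \cite{LLR,FRT}. It would be interesting to know whether $c(\de_p)=O(p)$ for all graphs.

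\section{Appendix}

We prove Lemma~\ref{lem:local} for general $p$. Put $m=\min\{p,2\}>1$. The derivative of $|\cdot|^p$ is $(m-1)$-H\"older on bounded sets. By homogeneity, for all real $A,B$ and $0<\eta\le1$,
\begin{equation}\label{eq:smooth}
\tfrac12\bigl(|A+\eta B|^p+|A-\eta B|^p\bigr)\le|A|^p+C_p\eta^m\bigl(|A|^p+|B|^p\bigr).
\end{equation}

\begin{proof}[Proof of Lemma~\ref{lem:local}]
Write $g=g^o_x$, $a=\de_p(x,z)/4$ and $t=h(x)-b$. We may assume $a\ge2b$. Since $4a\le h(x)+h(z)\le2t+3b$, we then have $t\ge a$.

An edge of weight $\si$ can be replaced by two edges in series, of weights $\si\lambda^{1-p}$ and $\si(1-\lambda)^{1-p}$, where $0<\lambda<1$. This does not change $\de_p$ on $V$, and $g$ extends by linear interpolation. So we may assume that no edge has $g<t-a$ at one end and $g>t-a$ at the other.

Define
\[
\psi:=\min\{(g-t+a)_+,\,a\},\qquad f:=g^x_z-2a,\qquad w:=\max\{-\psi,\min\{f,\psi\}\}.
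\]
Then $\psi(x)=\psi(z)=a$, $f(z)=2a$ and $f(x)=-2a$. So $w(z)=a$ and $w(x)=-a$. Also, $w$ vanishes wherever $\psi$ does. We have $\cE(\psi)\le a$ by Lemma~\ref{lem:potential}(a), and $\cE(f)=4a$. Since $|dw|\le\max\{|d\psi|,|df|\}$, it follows that $\cE(w)\le5a$.

Consider $u_\pm:=\min\{g,t-a\}+(\psi\pm\eta w)$. On each edge, one of the two summands is constant. So Lemma~\ref{lem:potential}(a) and \eqref{eq:smooth} give
\[
\tfrac12\bigl(\cE(u_+)+\cE(u_-)\bigr)\le(t-a)+a+6C_p\eta^ma.
\]
On the other hand, $u_\pm(o)=0$ and $u_+(z)=u_-(x)=t+\eta a$, while $h(x),h(z)\le t+2b$. By \eqref{eq:morrey} and Young's inequality,
\[
\cE(u_\pm)\ge\frac{(t+\eta a)^p}{(t+2b)^{p-1}}\ge p(t+\eta a)-(p-1)(t+2b)=t+p\eta a-2(p-1)b.
\]
Hence $(p\eta-6C_p\eta^m)a\le2(p-1)b$. Since $m>1$, we can choose $\eta=\eta(p)$ so that the coefficient of $a$ is positive. This proves the lemma.
\end{proof}

\begin{thebibliography}{99}
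\bibitem{ABPPW} N.~Albin, M.~Brunner, R.~Perez, P.~Poggi-Corradini and N.~Wiens, \emph{Modulus on graphs as a generalization of standard graph theoretic quantities}, Conform. Geom. Dyn. 19 (2015).
\bibitem{ACFP} N.~Albin, J.~Clemens, N.~Fernando and P.~Poggi-Corradini, \emph{Blocking duality for $p$-modulus on networks and applications}, arXiv:1612.00435.
\bibitem{AFP} N.~Albin, N.~Fernando and P.~Poggi-Corradini, \emph{Modulus metrics on networks}, arXiv:1803.03680.
\bibitem{AALO} V.~L. Alev, N.~Anari, L.~C. Lau and S.~Oveis Gharan, \emph{Graph clustering using effective resistance}, arXiv:1711.06530.
\bibitem{AM} R.~J. Aliaga and R.~Medina, \emph{Nagata dimension, separation modulus and stochastic embeddings into trees}, arXiv:2611.15672.
\bibitem{AKPW} N.~Alon, R.~Karp, D.~Peleg and D.~West, \emph{A graph-theoretic game and its application to the $k$-server problem}, SIAM J. Comput. 24 (1995).
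\bibitem{Bartal} Y.~Bartal, \emph{Probabilistic approximation of metric spaces and its algorithmic applications}, FOCS 1996.
\bibitem{BNS} N.~Buchbinder, J.~Naor and R.~Schwartz, \emph{Simplex partitioning via exponential clocks and the multiway cut problem}, STOC 2013.
\bibitem{Charikar} M.~Charikar, \emph{Similarity estimation techniques from rounding algorithms}, STOC 2002.
\bibitem{EEST} M.~Elkin, Y.~Emek, D.~Spielman and S.-H. Teng, \emph{Lower-stretch spanning trees}, SIAM J. Comput. 38 (2008).
\bibitem{FRT} J.~Fakcharoenphol, S.~Rao and K.~Talwar, \emph{A tight bound on approximating arbitrary metrics by tree metrics}, J. Comput. System Sci. 69 (2004).
\bibitem{Filtser} A.~Filtser, \emph{A face cover perspective to $\ell_1$ embeddings of planar graphs}, arXiv:1903.02758.
\bibitem{FG} D.~Freeman and C.~Gartland, \emph{Lipschitz functions on quasiconformal trees}, Fund. Math. 262 (2023).
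\bibitem{Gartland} C.~Gartland, \emph{Hyperbolic metric spaces and stochastic embeddings}, arXiv:2406.10986.
\bibitem{GNRS} A.~Gupta, I.~Newman, Y.~Rabinovich and A.~Sinclair, \emph{Cuts, trees and $\ell_1$-embeddings of graphs}, Combinatorica 24 (2004).
\bibitem{HT} J.~Hendrickx and J.~Tsitsiklis, \emph{Convergence of type-symmetric and cut-balanced consensus seeking systems}, IEEE Trans. Automat. Control 58 (2013).
\bibitem{Herbster} M.~Herbster, \emph{A triangle inequality for $p$-resistance}, NIPS Workshop on Networks Across Disciplines, 2010.
\bibitem{KK} L.~Kalman and R.~Krauthgamer, \emph{Flow metrics on graphs}, arXiv:2112.06916.
\bibitem{Kigami} J.~Kigami, \emph{Analysis on Fractals}, Cambridge University Press, 2001.
\bibitem{KPR} P.~Klein, S.~Plotkin and S.~Rao, \emph{Excluded minors, network decomposition, and multicommodity flow}, STOC 1993.
\bibitem{KT} J.~Kleinberg and \'E.~Tardos, \emph{Approximation algorithms for classification problems with pairwise relationships: metric labeling and Markov random fields}, J. ACM 49 (2002).
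\bibitem{LN} J.~R. Lee and A.~Naor, \emph{Extending Lipschitz functions via random metric partitions}, Invent. Math. 160 (2005).
\bibitem{LS} J.~R. Lee and A.~Sidiropoulos, \emph{Pathwidth, trees, and random embeddings}, arXiv:0910.1409.
\bibitem{Lewis} D.~R. Lewis, \emph{Finite dimensional subspaces of $L_p$}, Studia Math. 63 (1978).
\bibitem{LLR} N.~Linial, E.~London and Y.~Rabinovich, \emph{The geometry of graphs and some of its algorithmic applications}, Combinatorica 15 (1995).
\bibitem{LP} R.~Lyons and Y.~Peres, \emph{Probability on Trees and Networks}, Cambridge University Press, 2016.
\bibitem{MPX} G.~Miller, R.~Peng and S.~C. Xu, \emph{Parallel graph decompositions using random shifts}, SPAA 2013.
\bibitem{NS} A.~Naor and G.~Schechtman, \emph{Planar earthmover is not in $L_1$}, SIAM J. Comput. 37 (2007).
\bibitem{PSZZ} R.~Peng, S.~Sachdeva, P.~Zhang and Y.~Zhao, \emph{Nested effective resistance partitions and Eulerian sparsification}, arXiv:2612.03239.
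\bibitem{RR} Y.~Rabinovich and R.~Raz, \emph{Lower bounds on the distortion of embedding finite metric spaces in graphs}, Discrete Comput. Geom. 19 (1998).
\end{thebibliography}

\end{document}
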